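\documentclass[10pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\pr}{\mathbb{P}}
\newcommand{\X}{\mathcal{X}}
\newcommand{\Y}{\mathcal{Y}}
\newcommand{\Z}{\mathcal{Z}}
\newcommand{\W}{\mathcal{W}}
\newcommand{\V}{\mathcal{V}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\scL}{\mathcal{L}}
\newcommand{\scM}{\mathcal{M}}
\newcommand{\scO}{\mathcal{O}}
\newcommand{\red}{\mathrm{red}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\DeclareMathOperator{\CM}{CM}
\DeclareMathOperator{\DF}{DF}
\DeclareMathOperator{\ord}{ord}
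\DeclareMathOperator{\Sing}{Sing}
\DeclareMathOperator{\Sym}{Sym}

\title[The CM degree of K-semistable varieties]{Positivity and minimisation of the CM degree for K-semistable varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the CM degree of a flat polarised family over a curve is non-negative as soon as one fibre is K-semistable, and that a K-semistable fibre minimises the CM degree among all fillings of the punctured family. The polarisation is arbitrary, and the fibre is only assumed to be demi-normal. This establishes the semipositivity and the minimisation inequality predicted by the K-moduli conjecture, and implies that uniformly K-stable limits are unique.

Both results follow from a perturbation theorem, which replaces a family by test configurations for one of its fibres. It also extends the lower bound on the Calabi functional from test configurations to families.
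\end{abstract}

\maketitle

\section{Introduction}

The CM line bundle was introduced by Fujiki-Schumacher \cite{FS} and Tian \cite{Tian} in the study of constant scalar curvature K\"ahler (cscK) metrics. It lives on the base of any flat family of polarised varieties. When the base is a projective curve its degree is a number $\CM(\X,\scL)$, and for a compactified test configuration this number is the Donaldson-Futaki invariant. Thus K-semistability of $(X,L)$ says that the CM degree is non-negative on certain very special families with fibre $(X,L)$, namely those built from a $\C^*$-action.

The K-moduli conjecture predicts that these special families control all others (see \cite{Oda2} and the introductions of \cite{CP,Hat}). First, the CM degree of a family with K-semistable fibres should be non-negative. Second, by Odaka's CM minimisation conjecture, a K-semistable limit of a family over a punctured curve should have the smallest CM degree among all limits. These are the numerical statements behind the expected projectivity and separatedness of moduli spaces. They are known for Fano and canonically polarised varieties, but for general polarisations the known results need smoothness or a stability hypothesis of a different kind.

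Recall that a scheme is \emph{demi-normal} if it is reduced, of pure dimension, $S_2$, and nodal in codimension one. All normal varieties and all semi-log canonical schemes are demi-normal. Our first main result is:

\begin{theorem}\label{intro-pos}
Let $(\X,\scL)\to C$ be a flat polarised family over a smooth projective curve. If one fibre is demi-normal and K-semistable, then $\CM(\X,\scL)\geq 0$.
\end{theorem}

\noindent Nothing is assumed about the other fibres or the total space. Restricting to curves gives the following.

\begin{corollary}\label{intro-nef}
The CM line bundle of a flat family of demi-normal K-semistable polarised schemes over a projective base is nef.
\end{corollary}

Our second main result is:

\begin{theorem}\label{intro-min}
Let $(\X,\scL)$ and $(\X',\scL')$ be flat polarised families over a smooth projective curve $C$, isomorphic over $C\setminus\{0\}$. If $(\X_0,\scL_0)$ is demi-normal and K-semistable, then
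\[\CM(\X,\scL)\leq \CM(\X',\scL').\]
Suppose moreover that $(\X_0,\scL_0)$ is a uniformly K-stable normal variety, and that $\X'$ is normal along $\X'_0$. Then equality holds if and only if the isomorphism extends over $0$, after twisting $\scL'$ by a multiple of the fibre.
\end{theorem}

\begin{corollary}\label{intro-sep}
Suppose $(\X_0,\scL_0)$ is a uniformly K-stable normal variety and $(\X'_0,\scL'_0)$ is demi-normal and K-semistable. Then the isomorphism extends over $0$.
\end{corollary}

The equality statement has also been conjectured with K-stability in place of uniform K-stability. We do not prove that version.

We deduce these results from a statement with no stability hypothesis. Write $(X,L)$ for the distinguished fibre, $n=\dim X$ and $V=L^n$. Let $e=\CM(\X,\scL)$ in the setting of Theorem \ref{intro-pos}, and $e=\CM(\X',\scL')-\CM(\X,\scL)$ in that of Theorem \ref{intro-min}. When $X$ is a normal variety there is an associated probability measure $\nu$ on the real line. In the first case it is the limiting distribution of the Harder-Narasimhan slopes of the direct images of $\scL^k$, divided by $k$. In the second it records in the same way the relative position of the direct images of $\scL^k$ and $\scL'^k$. Let $\|\nu\|_q$ be the $L^q$-norm of $\lambda-\bar\lambda$ with respect to $\nu$, where $\bar\lambda$ is the mean.

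\begin{theorem}\label{intro-approx}
Suppose $X$ is demi-normal. For each integer $d\geq1$ there is a test configuration $\mathcal T_d$ for $(X,L)$ with
\[\DF(\mathcal T_d)\leq de+c_nV,\]
where $c_n$ depends only on $n$. If $X$ is a normal variety, the $\mathcal T_d$ can be chosen normal, with $d^{-1}\|\mathcal T_d\|_q\to\|\nu\|_q$ for all $1\leq q<\infty$.
\end{theorem}

The strategy resembles that of Dervan's proof of the $L^p$ lower bound on the Calabi functional \cite[Section 3.2]{Der}. There an inequality between the Donaldson-Futaki invariant and the norm is first proven for a convenient class of degenerations. It is then transported to all others by perturbation. One passes to a simple normal crossings model, moves the polarisation by a small multiple of an exceptional divisor, and uses the homogeneity of both sides under base change. For us the convenient degenerations are the test configurations, and the general ones are families over curves. Homogeneity is essential, since our perturbations change the invariant by an amount which is bounded but not small. In particular the bound of \cite{Der} itself extends to families.

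\begin{corollary}\label{intro-calabi}
Suppose $X$ is smooth and connected, and $(p,q)$ is a H\"older conjugate pair with $q<\infty$. Every K\"ahler metric $\omega\in c_1(L)$ satisfies
\[e\geq -c_n'V\,\|S(\omega)-\hat S\|_p\,\|\nu\|_q.\]
Here the norms use probability measures, and $c_n'$ is the dimensional constant in \cite[Theorem 1.4]{Der}.
\end{corollary}

\subsection{Comparison with other work}

Semipositivity of the CM line bundle is due to Fujiki-Schumacher for smooth families of cscK manifolds \cite{FS}. Fine-Ross obtained it from the method of Cornalba-Harris when a fibre is asymptotically Hilbert semistable, and showed that it fails without a stability hypothesis \cite{FR}. K-semistability does not imply asymptotic semistability \cite{WX}, so this method does not give Theorem \ref{intro-pos}. Positivity was proven by Patakfalvi-Xu for canonically polarised varieties \cite{PX}, and by Codogni-Patakfalvi and Xu-Zhuang for Fano varieties \cite{CP,XZ}. We borrow the use of the Harder-Narasimhan filtration from the last two papers.

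CM minimisation was proven by Wang-Xu for canonically polarised varieties \cite{WX}, and uniqueness of K-stable Fano limits by Blum-Xu \cite{BX}. The filtration we attach to two fillings comes from \cite{BX} and from Hattori \cite{Hat}, who proved minimisation for specially K-stable central fibres. The closest earlier result is that of Frey \cite{Frey}. He proves a lower bound on the Calabi functional of a smooth central fibre in terms of two fillings, so that this case of Corollary \ref{intro-calabi} is essentially his, and deduces minimisation for cscK manifolds. Together with the recent proof of Donaldson's conjecture on the Calabi functional \cite{His} (see also \cite{LW}), his bound gives the inequality of Theorem \ref{intro-min} when $\X_0$ is smooth. What is new in Theorem \ref{intro-min} is that $\X_0$ may be singular or reducible, as limits usually are.

One step in our proof approximates a filtration by test configurations while controlling the canonical class. This problem was isolated by Li \cite{Li} and Boucksom-Jonsson \cite{BJ}. Trusiani solved it for smooth varieties \cite{Tru}, and Fang-Han-Xia extended his approach to klt varieties \cite{FHX}. We claim no novelty for this step in those cases. As we need it without restrictions on the singularities, we include a complete proof. It starts from the multiplier ideal approach to Fujita approximation of Demailly-Ein-Lazarsfeld \cite{DEL}.

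\subsection{Outline}

Section \ref{sec-prelim} introduces adjoint filtrations and states our result about them, Theorem \ref{thm-filt}. This is proven in Section \ref{sec-perturb}. In Section \ref{sec-families} we construct adjoint filtrations from families, and prove the results stated above.

\vspace{3mm}
\noindent{\bf Notation and conventions:} We work over $\C$, with $n\geq1$. Pullbacks of divisors and line bundles to birational models are omitted from the notation. We write $P\leq P'$ when $P'-P$ is represented by an effective $\Q$-divisor. For nef $P\leq P'$ and nef $N$ on a variety of dimension $n+1$, we often use that $P^n.N\leq P'^n.N$ and $P^{n+1}\leq P'^{n+1}$. Our reference for vanishing theorems and multiplier ideals is \cite{Laz}.

\section{The CM degree and filtrations}\label{sec-prelim}

\subsection{Families and test configurations}

Let $(X,L)$ be a demi-normal polarised scheme. Set $R_k=H^0(X,L^k)$ and write
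\[\dim R_k=a_0k^n+a_1k^{n-1}+O(k^{n-2}),\qquad \hat S=2a_1/a_0.\]
A \emph{family} is a flat projective morphism $\pi:\X\to C$ to a smooth projective curve, with a relatively ample line bundle $\scL$. Suppose its general fibre is that of a family containing $(X,L)$. Then $\X$ is reduced and of pure dimension $n+1$. Let $\omega_{\X}$ be its dualising sheaf, and put
\[\E_k=\pi_*\scL^k,\qquad \E_k^+=\pi_*(\omega_{\X/C}\otimes\scL^k).\]
For $k\gg0$ we have $\deg\E_k=b_0k^{n+1}+b_1k^n+O(k^{n-1})$.

\begin{definition}
The \emph{CM degree} of the family is $\CM(\X,\scL)=n!(\hat Sb_0-2b_1)$.
\end{definition}

This is a positive multiple of the degree of the CM line bundle. It is unchanged by twisting $\scL$ by a line bundle from $C$, and is multiplied by $r^n$ on replacing $\scL$ by $\scL^r$. So it makes sense for $\Q$-line bundles, and we may always replace $\scL$ by a power. In particular we assume that $L$ is very ample. When $\X$ is normal, Riemann-Roch gives
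\begin{equation}\label{cm-normal}
\CM(\X,\scL)=K_{\X/C}.\scL^n+\frac{\hat S}{n+1}\scL^{n+1}.
\end{equation}

The \emph{Donaldson-Futaki invariant} $\DF(\mathcal T)$ of a test configuration \cite{Don} is the CM degree of its compactification over $\pr^1$. We say $(X,L)$ is \emph{K-semistable} if it is always non-negative. For a normal variety, $\|\mathcal T\|_q$ denotes the norm of the Duistermaat-Heckman measure of $\mathcal T$. \emph{Uniform K-stability} means that $\DF(\mathcal T)\geq\delta\|\mathcal T\|_1$ for some $\delta>0$ and all normal $\mathcal T$. This agrees with the definition using the minimum norm \cite{BHJ,Der}.

\begin{lemma}\label{duality}
We have $\deg\E_k^+=b_0k^{n+1}-b_1k^n+O(k^{n-1})$.
\end{lemma}

\begin{proof}
As $\X$ is reduced and of pure dimension, the cohomology sheaves of its dualising complex other than $\omega_\X$ have support of dimension at most $n-1$. Serre duality gives
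\[\chi(\omega_\X\otimes\scL^k)=(-1)^{n+1}\chi(\scL^{-k})+O(k^{n-1}).\]
If $C$ has genus $g$, then up to $O(k^{n-1})$ we have $\chi(\scL^k)=\deg\E_k+(1-g)a_0k^n$ and $\chi(\omega_\X\otimes\scL^k)=\deg\E_k^++(g-1)a_0k^n$. The result follows.
\end{proof}

\subsection{Adjoint filtrations}

Let $Y\to X$ be the normalisation, $D\subset Y$ the conductor and $D_X\subset X$ its image. Thus $D$ is a reduced divisor of degree two over $D_X$, and sections of $L^k$ on $Y$ which vanish along $D$ descend to $X$. Fix a resolution $\tilde X\to Y$, isomorphic over the smooth locus of $X$, such that:
\begin{itemize}
\item the ideal of $\Sing X$ pulls back to $\scO(-Z_1)$, where the support $B$ of $Z_1$ has simple normal crossings;
\item there is an effective divisor $Z_0$, exceptional over $Y$, with $-Z_0$ relatively ample.
\end{itemize}
The components of $X$ and $\tilde X$ are denoted $X_j$ and $\tilde X_j$. A holomorphic $n$-form on $\tilde X_j$, extended by zero, is a section of $\omega_X$.

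A \emph{filtration} $\F$ of $R=\bigoplus R_k$ is a decreasing, left continuous family of subspaces $\F^\lambda R_k$, $\lambda\in\mathbb R$, with $\F^\lambda R_k\cdot\F^\mu R_l\subset\F^{\lambda+\mu}R_{k+l}$. We require that, for some integer $\Lambda\geq1$,
\begin{equation}\label{bounded}
\F^kR_k=R_k,\qquad \F^\lambda R_k=0\ \text{ for }\lambda>\Lambda k.
\end{equation}
Let $w_\F(k)$ be the sum of the jumping numbers on $R_k$, counted with multiplicity. When $X$ is a normal variety we put $u_\F(\lambda)=\lim n!k^{-n}\dim\F^{k\lambda}R_k$. Then $\nu_\F=-V^{-1}du_\F$ is the limiting distribution of the jumping numbers divided by $k$ \cite{BC}.

\begin{definition}\label{def-adjoint}
Let $\scM\subset\omega_X$ be a coherent subsheaf, equal to $\omega_X$ in codimension one, and set $M_k=H^0(X,\scM\otimes L^k)$. A filtration $\G$ of the spaces $M_k$, $k\gg0$, is \emph{adjoint} to $\F$ if the following hold.
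\begin{itemize}
\item[(i)] $\F^\lambda R_l\cdot\G^\mu M_k\subset\G^{\lambda+\mu}M_{k+l}$.
\item[(ii)] Let $\lambda\in\Q$ and let $s$ be a non-zero holomorphic $L^k$-valued $n$-form on some $\tilde X_j$. Suppose there is an $l\geq1$ such that
\begin{equation}\label{L2}
\ord_E(s)+1\geq \tfrac1l\min\{\ord_E(\sigma):\sigma\in\F^{l\lambda}R_{lk}\}
\end{equation}
for every prime divisor $E$ on every smooth model of $\tilde X_j$. Then $s\in\G^\lambda M_k$.
\end{itemize}
\end{definition}

Condition (ii) is an algebraic form of the $L^2$ extension property. By (i), \eqref{bounded} and finite generation of the module $\bigoplus M_k$, we have $\G^0M_k=M_k$ for $k\gg0$. We define $w_\G(k)$ in the same way as $w_\F(k)$.

\begin{theorem}\label{thm-filt}
Let $\G$ be adjoint to $\F$, and suppose
\[w_\F(k)=bk^{n+1}+o(k^{n+1}),\qquad w_\G(k)-w_\F(k)\leq\frac{\kappa}{n!}k^n+o(k^n).\]
For each integer $d\geq1$ there is a test configuration $\mathcal T_d$ for $(X,L)$ with
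\[\DF(\mathcal T_d)\leq d(\kappa+n!\hat Sb)+c_nV.\]
If $X$ is a normal variety, the $\mathcal T_d$ can be chosen normal, with $d^{-1}\|\mathcal T_d\|_q\to\|\nu_\F\|_q$ for $1\leq q<\infty$.
\end{theorem}

\subsection{Intersection numbers of a filtration}\label{sec-int}

From here until the last proof of Section \ref{sec-perturb}, we assume that $\F$ and $\G$ satisfy the hypotheses of Theorem \ref{thm-filt} and have \emph{integral} jumping numbers. We only use (ii) for integral $\lambda$.

Let $T=\tilde X\times\pr^1$, with coordinate $t$ on $\pr^1$. Write $T_0$ for the fibre over $0$, $\xi$ for the class of a fibre, and $A=L+\Lambda\xi$. A \emph{model} is a smooth projective $\Y$ with a $\C^*$-equivariant morphism to $T$, isomorphic away from $T_0$, such that $\Y_{0,\red}+B_\Y$ has simple normal crossings. Here $B_\Y$ is the strict transform of $B\times\pr^1$. A divisor is \emph{vertical} if it is supported over $t=0$. Put
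\[\Theta_\Y=K_\Y+\Y_{0,\red}+\Y_\infty.\]
If $\Z$ dominates $\Y$, log canonicity of simple normal crossings pairs gives
\begin{equation}\label{monotone}
\Theta_\Y\leq\Theta_\Z,\qquad \Theta_\Y+B_\Y\leq\Theta_\Z+B_\Z,
\end{equation}
with vertical differences.

For invariant effective $\Q$-divisors $\Gamma,\Gamma'$, one of which is vertical, $\min\{\Gamma,\Gamma'\}$ denotes $1/r$ times the divisor of the ideal $\scO(-r\Gamma)+\scO(-r\Gamma')$. Here $r$ is divisible, and we work on a model where this ideal is principal. If $N-\Gamma$ and $N-\Gamma'$ are semiample, so is $N-\min\{\Gamma,\Gamma'\}$.

The Rees algebra of $\F$ gives a graded linear series
\[U_k=\bigoplus_{\lambda=0}^{\Lambda k}t^{\Lambda k-\lambda}\F^\lambda R_k\subset H^0(T,kA),\qquad \dim U_k=w_\F(k)+\dim R_k.\]
By \eqref{bounded} it contains $t^{(\Lambda-1)k}H^0(X\times\pr^1,k(L+\xi))$. Its base ideal $\mathfrak a_k$ is invariant, so defines a vertical divisor $\Phi_k$ on some model, with $0\leq\Phi_k\leq(\Lambda-1)kT_0$. The classes
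\[P_k=A-\Phi_k/k\]
are semiample, and $P_k\leq P_l\leq A$ when $k$ divides $l$. Limits in $l$ will be taken along the factorials. Define
\[v=\lim_l P_l^{n+1},\qquad \la\Gamma\ra=\lim_lP_l^n.\Gamma\]
for any $\Q$-divisor $\Gamma$ on a smooth projective birational model of $T$. The second limit exists by monotonicity when $\Gamma$ is ample, and hence always. We have $\la\Gamma\ra\geq0$ for effective $\Gamma$, as well as $\la\xi\ra=V$ and $\la P_l\ra\leq v$.

These numbers are sums over the components of $T$. On each component $v>0$, and the Khovanskii-Teissier inequality gives
\begin{equation}\label{KT}
N^{n+1}\leq v^{-n}\la N\ra^{n+1}\qquad\text{for nef }N.
\end{equation}

We use Fujita approximation in the following form \cite{LM,Jow}. Suppose a graded linear series on an irreducible projective variety defines birational maps in all large degrees. Then its volume exists as a limit, and is the limit of the normalised self-intersection numbers of its moving parts. This has two consequences.

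First, $v=(n+1)!\,b$. Indeed, $\dim U_k$ is at most the sum of the dimensions of its restrictions to the components of $T$. The reverse inequality holds to leading order, as one sees on multiplying by fixed sections supported on single components.

Second, let $H$ be a very general member of a very ample linear system on a component of a model. It contains no centre of any of the countably many exceptional divisors involved in the $P_l$, so
\begin{equation}\label{restricted}
\dim (U_k|_H)=\la H\ra\frac{k^n}{n!}+o(k^n).
\end{equation}

\section{From filtrations to test configurations}\label{sec-perturb}

\subsection{A bound on the canonical class}

The adjoint filtration is used only in the following result.

\begin{proposition}\label{canonical-bound}
For every model $\Y$ we have $\la\Theta_\Y+B_\Y\ra\leq\kappa$.
\end{proposition}

\begin{proof}
For each $k$ choose a model $\Z=\Z_k$ dominating $\Y$ on which $\Phi_k$ is defined. We estimate $h^0(\Z,kP_k+\Theta_\Z)$ from both sides.

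\emph{Step 1.} Let $U'_k\subset U_k$ be the space of sections vanishing on $\Sing X\times\pr^1$. We claim that
\begin{equation}\label{step1}
h^0(\Z,kP_k+\Theta_\Z)\geq\dim U'_k+\la\Theta_\Y+B_\Y\ra\frac{k^n}{n!}-o(k^n).
\end{equation}
It is enough to prove this on each component, with $U_k$ and $U_k'$ replaced by their restrictions.

Write $\Theta_\Y+B_\Y\sim H_1-H_2$ with $H_1,H_2$ very ample and very general. Let $\Sigma_k\subset H^0(\Y,kA+H_1)$ be the span of $U'_k\cdot H^0(\Y,H_1)$. The kernel of the restriction of $\Sigma_k$ to $H_1$ contains a copy of $U_k'$. Moreover $U'_k$ contains the product of $U_{k-c}$ with a fixed non-zero element of $U'_c$, for some $c$. By \eqref{restricted},
\[\dim\Sigma_k\geq\dim U'_k+\la H_1\ra k^n/n!-o(k^n).\]

As $L+\xi$ is big, for large $c$ there is a non-zero section $\gamma$ of $c(L+\xi)-H_1$ vanishing on $B_\Y$. Its products with sections of $H_1$ vanish along the conductor, so descend to $X\times\pr^1$. Hence $t^{(\Lambda-1)c}\gamma\cdot\Sigma_k\subset U_{k+c}$. We may assume $\gamma$ does not vanish identically on $H_2$, and \eqref{restricted} gives
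\[\dim(\Sigma_k|_{H_2})\leq\la H_2\ra k^n/n!+o(k^n).\]

On $\Z$, the elements of $\Sigma_k$ vanish along $\Phi_k+B_\Z$, and the pullback of $H_2$ has no component in common with this divisor. Dividing by the equation of $H_2$ therefore embeds the kernel of $\Sigma_k\to\Sigma_k|_{H_2}$ in
\[H^0(\Z,kA+\Theta_\Y+B_\Y-\Phi_k-B_\Z).\]
By \eqref{monotone} this is contained in $H^0(\Z,kP_k+\Theta_\Z)$, proving \eqref{step1}.

\emph{Step 2.} The space $H^0(\Z,kP_k+\Theta_\Z)$ is $\C^*$-invariant. It thus has a basis of forms $t^{\Lambda k-\lambda}s\wedge dt/t$, with $\lambda\geq0$ an integer and $s$ a holomorphic $L^k$-valued $n$-form on some $\tilde X_j$. We claim that $s\in\G^\lambda M_k$.

Take a basis of $R_k$ compatible with $\F$. Let $\sigma_a$ be those of its elements which are non-zero on $X_j$, and $\lambda_a$ their jumping numbers. The pair $(\Z,\Z_{0,\red}+\Z_\infty)$ is log canonical. So for any divisorial valuation, the log discrepancy of our form is at least the order of $\mathfrak a_k$. Apply this to the monomial valuation with weight $c\in\Q_{>0}$ on a prime divisor $E$ over $\tilde X_j$, and weight $1$ on $t$. With $\alpha=\ord_E(s)+1$, we obtain
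\[\max_a\big\{(\lambda_a-\lambda)+c(\alpha-\ord_E\sigma_a)\big\}\geq0.\]
This holds for all real $c\geq0$ by continuity. Hence no line strictly separates the points $(\lambda_a-\lambda,\alpha-\ord_E\sigma_a)$ from the closed positive quadrant, and their convex hull meets that quadrant. In other words, the minimum of $\sum x_a\ord_E\sigma_a$ on the rational polytope
\[\Big\{x_a\geq0,\quad\sum x_a=1,\quad\sum x_a\lambda_a\geq\lambda\Big\}\]
is at most $\alpha$. The minimum is attained at a vertex, and the polytope does not depend on $E$. Let $l$ be a common denominator for its vertices. For each vertex $x$ we have $\prod\sigma_a^{lx_a}\in\F^{l\lambda}R_{lk}$. So \eqref{L2} holds, and the claim follows.

Writing $M_k^\circ\subset M_k$ for the forms which are holomorphic on $\tilde X$, we have shown
\begin{equation}\label{step2}
h^0(\Z,kP_k+\Theta_\Z)\leq\sum_{\lambda\geq0}\dim(\G^\lambda M_k\cap M_k^\circ).
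\end{equation}

\emph{Step 3.} It remains to account for the conductor. Let $r(k)=O(k^n)$ be the dimension of the restriction of $U_k$ to $D_X\times\pr^1$. The rest of $\Sing X$ has codimension at least two, so
\[\dim U'_k=\dim U_k-r(k)+O(k^{n-1}).\]
For some large $c$, choose $h\in\G^0M_c$ generating $\omega_X\otimes L^c$ at the generic points of $D_X$. It has poles along $D$, so $\sigma h\in M_k^\circ$ only if $\sigma$ vanishes on $D_X$. By Definition \ref{def-adjoint}(i),
\[w_\G(k)+\dim M_k=\sum_{\lambda\geq0}\dim\G^\lambda M_k\geq\sum_{\lambda\geq0}\dim(\G^\lambda M_k\cap M_k^\circ)+r(k-c).\]
Combine this with \eqref{step1}, \eqref{step2} and $\dim M_k-\dim R_k=O(k^{n-1})$. We get
\[w_\G(k)-w_\F(k)\geq\la\Theta_\Y+B_\Y\ra\frac{k^n}{n!}-\big(r(k)-r(k-c)\big)-o(k^n).\]
Since $r(k)=O(k^n)$, the lower limit of $k^{-n}(r(k)-r(k-c))$ is at most zero. The result follows.
\end{proof}

\subsection{The perturbation}

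The classes $P_l$ are defined on higher and higher models, and Proposition \ref{canonical-bound} does not control their intersections with the canonical classes of those models. We replace them with better behaved classes.

\begin{proposition}\label{perturbation}
There are models $\Z_m$ and invariant semiample $\Q$-divisors $\bar Q_m=A-\Gamma_m$ on $\Z_m$, with $0\leq\Gamma_m\leq\Lambda T_0$, such that $\bar Q_m^{n+1}\to v$ and
\[\limsup_{m\to\infty}\,(\Theta_{\Z_m}+B_{\Z_m}).\bar Q_m^n\leq\kappa+(n+1)(3n+4)V.\]
If $X$ is a normal variety, the filtrations $\F_m$ of the test configurations defined by the $\bar Q_m$ satisfy $u_{\F_m}\to u_\F$ in $L^1([0,\Lambda])$.
\end{proposition}

The following lemma allows us to neglect the exceptional divisors of $\tilde X\to Y$.

\begin{lemma}\label{exceptional}
Let $Z$ be a positive multiple of $Z_0\times\pr^1$, and set $Z_{(a)}=\min\{Z,aT_0\}$. Then $\la Z-Z_{(a)}\ra\to0$ as $a\to\infty$.
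\end{lemma}

\begin{proof}
Fix $c$ such that $cL-Z$ is semiample, and let $\epsilon=\Lambda/a$. Write $P_l=A-\Gamma$, and consider the semiample class
\[P'=A+\epsilon cL-\min\{\Gamma,\epsilon Z\}.\]
Near the support of $Z-Z_{(a)}$ we have $Z\geq aT_0$, and so $\epsilon Z\geq\Gamma$. Thus $P'$ agrees with $P_l+\epsilon cL$ there, and
\[P_l^n.(Z-Z_{(a)})\leq P'^n.(Z-Z_{(a)})\leq P'^n.Z=P'^n.cL-P'^n.(cL-Z).\]
As $A+\epsilon(cL-Z)\leq P'\leq A+\epsilon cL$, the right hand side is at most
\[(A+\epsilon cL)^n.cL-(A+\epsilon(cL-Z))^n.(cL-Z)=A^n.Z+O(\epsilon).\]
This bound is independent of $l$, and $A^n.Z=0$ because $Z_0$ is exceptional.
\end{proof}

\begin{proof}[Proof of Proposition \ref{perturbation}]
On each component of $T$, the number $\la\Theta_\Y\ra$ increases with $\Y$ by \eqref{monotone}. The sum over the components is at most $\kappa$, so each term is bounded above. We now work on one component, and until further notice $v$ and $V$ refer to that component. Choose $\Y$ such that
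\begin{equation}\label{choice}
\la\Theta_\Z-\Theta_\Y\ra\leq V\qquad\text{for all models $\Z$ dominating $\Y$.}
\end{equation}

\emph{Step 1: the construction.} There is an ample divisor on $\Y$ of the form
\[G=cA-Z-\Gamma,\]
with $Z$ a positive multiple of $Z_0\times\pr^1$ and $\Gamma$ effective and vertical. Passing to a multiple, we assume that $G$ is very ample and that $G-K_\Y-(n+1)H$ is ample, for some very ample $H$.

Let $\mathcal J_m=\mathcal J(\mathfrak a_\bullet^m)$ be the asymptotic multiplier ideal on $\Y$. It is invariant, and defines a vertical divisor $\Psi_m$ on some model. By Nadel vanishing and Castelnuovo-Mumford regularity, $\mathcal J_m\otimes\scO(mA+G)$ is globally generated. Subadditivity \cite{DEL} gives $\mathfrak a_l\subset\mathcal J_m^{l/m}$ whenever $m$ divides $l$, that is,
\begin{equation}\label{psi-upper}
\Psi_m\leq m\Phi_l/l.
\end{equation}
On the other hand, for divisible $l$ we have $\mathcal J_m=\mathcal J(\mathfrak a_l^{m/l})$. On a suitable model $\Z$ this gives
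\begin{equation}\label{psi-lower}
\Psi_m\geq\lfloor m\Phi_l/l\rfloor-K_{\Z/\Y}\geq m\Phi_l/l-(\Theta_\Z-\Theta_\Y)-\Y_{0,\red}.
\end{equation}
Define
\[Q_m=(m+c)A-\min\{\Psi_m+Z+\Gamma,\ (m+c)\Lambda T_0\},\qquad \bar Q_m=\frac{Q_m}{m+c},\]
on a model $\Z_m$ dominating $\Y$. Both $mA+G-\Psi_m$ and $(m+c)L$ are base point free, and hence so is $Q_m$. By \eqref{psi-upper},
\begin{equation}\label{Q-lower}
Q_m\geq mP_l+G\qquad\text{whenever $m$ divides $l$.}
\end{equation}

Using Lemma \ref{exceptional}, fix $a$ with $\la Z-Z_{(a)}\ra\leq V$. Since $\Psi_m\leq m(\Lambda-1)T_0$, for large $m$ we have $\Psi_m+Z_{(a)}+\Gamma\leq(m+c)\Lambda T_0$. Therefore
\[Q_m\leq mA+G-\Psi_m+(Z-Z_{(a)}).\]
Now \eqref{choice}, \eqref{psi-lower} and $\la\Y_{0,\red}\ra\leq V$ give
\begin{equation}\label{Q-upper}
\la Q_m\ra\leq mv+\la G\ra+3V.
\end{equation}

\emph{Step 2: convergence.} Let $N$ be a fixed ample class on $\Y$. By \eqref{Q-lower}, we have $\liminf\bar Q_m^{n+1}\geq v$ and $\liminf\bar Q_m^n.N\geq\la N\ra$. By \eqref{KT} and \eqref{Q-upper}, for every $\epsilon\geq0$,
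\[\limsup\big(\bar Q_m^{n+1}+(n+1)\epsilon\,\bar Q_m^n.N\big)\leq\limsup(\bar Q_m+\epsilon N)^{n+1}\leq v^{-n}(v+\epsilon\la N\ra)^{n+1}.\]
Taking $\epsilon=0$, and then letting $\epsilon$ decrease to zero, shows that
\begin{equation}\label{convergence}
\bar Q_m^{n+1}\to v,\qquad \bar Q_m^n.N\to\la N\ra.
\end{equation}
By linearity the latter holds for every divisor $N$ on $\Y$.

\emph{Step 3: the discrepancy.} We bound $\Xi.Q_m^n$, where $\Xi=\Theta_{\Z_m}-\Theta_\Y$. Fix a very ample $H'$ on $\Y$ with $\Theta_\Y+H'$ very ample. Let
\[Q'=(n+1)Q_m+\Theta_\Y+H',\]
and let $Q''$ be the moving part of $|Q'+\Xi|$, on a resolution of its base ideal. As $Q'$ is base point free, the fixed part $\Xi'$ satisfies $0\leq\Xi'\leq\Xi$. In particular it is vertical, and $Q''-Q'=\Xi-\Xi'$ is effective.

We claim that $\Xi'.Q_m^n=0$. Divisors exceptional over $\Z_m$ do not contribute. So let $E$ be a vertical prime divisor on $\Z_m$ with $E.Q_m^n>0$. There are sections $s_0,\ldots,s_n$ of $Q_m$, with $s_0|_E\neq0$, such that the $s_i/s_0$ restrict to a transcendence basis of $\C(E)$. The Jacobian
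\[s_0^{n+1}\,d(s_1/s_0)\wedge\cdots\wedge d(s_n/s_0)\wedge\frac{dt}{t}\]
is a section of $(n+1)Q_m+\Theta_{\Z_m}$. At a general point of $E$, the $s_i/s_0$ and an equation of $E$ form a system of coordinates, while $dt/t$ has a simple pole with non-zero residue. Hence this section does not vanish along $E$. Multiplying by a general section of $H'$ shows that $E$ is not a fixed component of $|Q'+\Xi|$, proving the claim.

Since $Q'-(n+1)Q_m$ is nef, it follows that
\begin{equation}\label{jacobian}
(n+1)^n\,\Xi.Q_m^n\leq(Q''-Q').Q'^n\leq Q''^{n+1}-Q'^{n+1}.
\end{equation}
Put $M=(n+1)m$ and $N=(n+1)G+\Theta_\Y+H'$. The class $N$ is ample and independent of $m$. By \eqref{Q-lower} we have $Q'\geq MP_l+N$, and letting $l\to\infty$ gives
\[Q'^{n+1}\geq M^{n+1}v+(n+1)M^n\la N\ra.\]
By \eqref{choice} and \eqref{Q-upper},
\[\la Q''\ra\leq\la Q'\ra+\la\Xi\ra\leq Mv+\la N\ra+(3n+4)V.\]
Thus \eqref{KT} gives
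\[Q''^{n+1}\leq M^{n+1}v+(n+1)M^n\big(\la N\ra+(3n+4)V\big)+O(m^{n-1}).\]
The terms involving $N$ cancel in \eqref{jacobian}, leaving
\[\limsup\,\Xi.\bar Q_m^n\leq(n+1)(3n+4)V.\]

Now $B_{\Z_m}\leq B_\Y$, so $\Theta_{\Z_m}+B_{\Z_m}\leq\Theta_\Y+B_\Y+\Xi$. Apply \eqref{convergence}, sum over the components, and use Proposition \ref{canonical-bound}. This proves the stated inequality.

\emph{Step 4: the measures.} Suppose $X$ is a normal variety. For divisible $k$ and integers $0\leq\lambda\leq\Lambda k$, the space $\F_m^\lambda R_k$ consists of those $\sigma$ for which $t^{\Lambda k-\lambda}\sigma$ is a section of $k\bar Q_m$ (see \cite{BHJ}). Fix a non-zero weight vector $t^{\Lambda c-\mu}\gamma$ in $H^0(\Y,G)$, so that $\gamma\in R_c$ and $\mu\geq0$. By \eqref{Q-lower}, multiplication by $\gamma^{l/m}$ embeds $\F^\lambda R_l$ in $\F_m^\lambda R_{l(m+c)/m}$. Hence
\[u_{\F_m}(\lambda)\geq\Big(\frac m{m+c}\Big)^nu_\F\Big(\frac{m+c}m\lambda\Big)\]
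almost everywhere. The right hand side converges to $u_\F$ in $L^1$. The integral of the left hand side is $\bar Q_m^{n+1}/(n+1)$, which converges to $v/(n+1)=\int_0^\Lambda u_\F$. So $u_{\F_m}\to u_\F$ in $L^1$.
\end{proof}

\subsection{Gluing along the conductor}

The classes $\bar Q_m$ define test configurations for the components of $Y$, which need not glue. A further perturbation repairs this.

\begin{lemma}\label{gluing}
Let $Q=A-\Gamma$ be an invariant semiample $\Q$-divisor on a model $\Z$, with $0\leq\Gamma\leq\Lambda T_0$. There is a test configuration $\mathcal T$ for $(X,L)$ with
\[\DF(\mathcal T)\leq(\Theta_\Z+B_\Z).Q^n+\frac{\hat S}{n+1}Q^{n+1}+2V.\]
If $X$ is a normal variety, one can take $\mathcal T$ to be the ample model of $Q$ over $\pr^1$.
\end{lemma}

\begin{proof}
Note that $K_{\Z/\pr^1}\sim\Theta_\Z+\Z_0-\Z_{0,\red}\leq\Theta_\Z+\xi$, and $\xi.Q^n=V$. When $X$ is normal, the result follows from \eqref{cm-normal}.

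In general, fix $c$ such that $cL-Z_1$ is semiample, where $Z_1$ also denotes $Z_1\times\pr^1$. For small rational $\epsilon>0$ put
\[Q_\epsilon=A+\epsilon cL-\min\{\Gamma+\epsilon Z_1,\ \Lambda T_0\}.\]
For divisible $r$, the class $rQ_\epsilon$ is generated by two invariant spaces of sections of $r(A+\epsilon cL)$. The first consists of the sections vanishing along $r(\Gamma+\epsilon Z_1)$, and the second is $t^{r\Lambda}R_{r(1+\epsilon c)}$. Both descend to $X\times\pr^1$, the first because its elements vanish along the conductor. The closure of the image of $X\times(\pr^1\setminus\{0\})$ under the resulting embedding is a compactified test configuration for $(X,(1+\epsilon c)L)$.

Let $\mathcal T$ be obtained from it by normalising along $t=0$. That is, its functions are those on the normalisation $\mathcal T^\nu$ which descend away from $t=0$. The sheaf $\scO_{\mathcal T^\nu}/\scO_{\mathcal T}$ has no $t$-torsion. Its support therefore agrees in dimension $n$ with the closure of $D_X\times\C^*$, along which it has generic length one. Let $\mathcal D\subset\mathcal T^\nu$ be the closure of $D\times\C^*$. As in \cite{Oda1}, Riemann-Roch gives
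\[\DF(\mathcal T)=(K_{\mathcal T^\nu/\pr^1}+\mathcal D).Q_\epsilon^n+\frac{\hat S}{(1+\epsilon c)(n+1)}Q_\epsilon^{n+1}.\]

The ideal defining the minimum in $Q_\epsilon$ is locally generated by two monomials in the components of $\Z_{0,\red}+B_\Z$. Its normalised blowup is therefore toroidal, and is crepant for $\Theta_\Z+B_\Z$. This blowup dominates $\mathcal T^\nu$, and $B$ contains the strict transform of $D$. Hence
\[(K_{\mathcal T^\nu/\pr^1}+\mathcal D).Q_\epsilon^n\leq(\Theta_\Z+B_\Z+\xi).Q_\epsilon^n.\]
Finally, there are inequalities of nef classes
\[Q+\epsilon(cL-Z_1)\leq Q_\epsilon\leq Q+\epsilon cL.\]
So $Q_\epsilon^{n+1}\to Q^{n+1}$ and $Q_\epsilon^n.N\to Q^n.N$ as $\epsilon\to0$, for every ample, and hence every, divisor $N$ on $\Z$. Taking $\epsilon$ small and dividing the polarisation by $1+\epsilon c$ gives the result.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-filt}]
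If the jumping numbers are integers, apply Lemma \ref{gluing} to $\bar Q_m$ for large $m$. As $v=(n+1)!\,b$, we obtain test configurations with
\[\DF\leq\kappa+n!\hat Sb+\big((n+1)(3n+4)+3\big)V.\]
The error term does not depend on $\F$, $\G$ or $\Lambda$.

In general, define integral filtrations by $\F_{(d)}^\lambda=\F^{\lambda/d}$ and $\G_{(d)}^\lambda=\G^{\lambda/d}$ for integers $\lambda$. They satisfy \eqref{bounded} with $d\Lambda$ in place of $\Lambda$, and Definition \ref{def-adjoint} for integral indices. Each jumping number $\lambda$ is replaced by $\lfloor d\lambda\rfloor$, so $b$ becomes $db$ and $\kappa$ may be taken to be $d\kappa+V$. This proves the inequality, with $c_n=(n+1)(3n+4)+4$.

If $X$ is a normal variety then $u_{\F_{(d)}}(d\lambda)=u_\F(\lambda)$ almost everywhere. For each $d$, choose $m$ so large that the Duistermaat-Heckman measure of $\mathcal T_d$, rescaled by $1/d$, has distribution function within $1/d$ of that of $\nu_\F$ in $L^1$. All these measures are supported in $[0,\Lambda]$, so their norms converge.
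\end{proof}

\section{Families over curves}\label{sec-families}

\subsection{Extension of forms}

Let $(\X,\scL)\to C$ be a family whose fibre $(X,L)$ over $0$ is demi-normal, and let $z$ be a local parameter at $0$. Put $\scM=\omega_{\X/C}|_X$. Since $\omega_\X$ is $S_2$, adjunction identifies $\scM$ with a subsheaf of $\omega_X$. The two agree wherever $X$ is Cohen-Macaulay, and so in codimension one. After replacing $\scL$ by a power, we assume that the fibre of $\E_k$ over $0$ is $R_k$, and that $\Sym^k\E_1\to\E_k$ is surjective, for all $k\geq1$. For $k\gg0$ the fibre of $\E_k^+$ over $0$ is $M_k$.

We will filter these fibres by subsheaves of $\E_k$ and $\E^+_k$. To verify Definition \ref{def-adjoint}(ii) we use the following set-up. Let $s$, $\lambda$ and $l$ be as in that condition, and let $\V\subset\E_{lk}$ be a subsheaf with image $\F^{l\lambda}R_{lk}$ in $R_{lk}$. Let $f:\W\to C$ be a projective resolution of the irreducible component of $\X$ containing $X_j$, such that:
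\begin{itemize}
\item the image of $f^*\V\to\scL^{lk}$ is $\scL^{lk}(-\Delta)$ for a divisor $\Delta$;
\item $\Delta+\W_0$ has simple normal crossings support.
\end{itemize}
Since $\X$ is smooth at the generic point of $X_j$, the strict transform $S$ of $X_j$ is a component of $\W_0$ of multiplicity one. By \eqref{L2} it is not contained in $\Delta$. For rational $0<\eta<1$, set $\Delta_\eta=\lfloor(1-\eta)\Delta/l\rfloor$.

\begin{lemma}\label{extension}
Over a neighbourhood of $0$ there is a section $\tilde s$ of $K_\W+S+k\scL-\Delta_\eta$ with residue $s$ along $S$. The form $z\tilde s/dz$ defines a local section of $\E_k^+$ which restricts to $s$ on $X$.
\end{lemma}

\begin{proof}
The divisor $\Delta|_S$ is the fixed divisor of $\F^{l\lambda}R_{lk}$. For a prime divisor $E\subset S$ we have $\ord_E(s)+1>0$, so \eqref{L2} implies
\[\ord_E(s)+1>(1-\eta)\ord_E(\Delta|_S)/l.\]
Thus $s$ is a section of $K_S+kL-\Delta_\eta|_S$. The $\Q$-divisor
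\[k\scL-(1-\eta)\Delta/l=(1-\eta)(k\scL-\Delta/l)+\eta k\scL\]
is nef and big over $C$. Kawamata-Viehweg vanishing gives $R^1f_*\scO(K_\W+k\scL-\Delta_\eta)=0$, and so $s$ lifts to a section $\tilde s$ as required.

The form $z\tilde s$ is holomorphic on $\W$, so the trace map makes it a section of $\omega_\X\otimes\scL^k$. The restriction of $z\tilde s/dz$ to $X$ is the residue of $\tilde s$. This is $s$ on $X_j$, and zero on the other components.
\end{proof}

\subsection{The Harder-Narasimhan filtration}

Twisting $\scL$ by a line bundle from $C$, we assume that all the Harder-Narasimhan slopes of $\E_1$ are at least one. Then $\scL$ is ample on $\X$. Let $\F^\lambda R_k$ be the fibre over $0$ of the largest subbundle of $\E_k$ all of whose slopes are at least $\lambda$. Define $\G^\lambda M_k$ in the same way using $\E_k^+$.

Minimal slopes are additive under tensor products. This shows that $\F$ is multiplicative, that $\F^kR_k=R_k$, and that Definition \ref{def-adjoint}(i) holds. The upper bound in \eqref{bounded} is also standard. If $\E_k$ has a slope greater than $\lambda+g$, with $\lambda$ an integer and $g$ the genus of $C$, then $\scL^k(-\lambda X)$ has a non-zero section. Intersecting with $\scL^n$ on a component of $\X$ bounds $\lambda/k$.

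\begin{proposition}\label{HN}
The filtration $\G$ is adjoint to $\F$. The hypotheses of Theorem \ref{thm-filt} hold with $\kappa+n!\hat Sb=\CM(\X,\scL)$.
\end{proposition}

\begin{proof}
We have $w_\F(k)=\deg\E_k$ and $w_\G(k)=\deg\E_k^+$. By Lemma \ref{duality} we may take $b=b_0$ and $\kappa=-2\,n!\,b_1$, which gives the second statement.

It remains to verify (ii). Take $\V\subset\E_{lk}$ to be the Harder-Narasimhan subbundle with slopes at least $l\lambda$, and fix a rational $\lambda'<\lambda$. For large divisible $r$, the bundle $\Sym^r\V\otimes\scO_C(-rl\lambda'\cdot0)$ is globally generated. Its sections define a singular hermitian metric on $\scL^k$ over $\W$, with divisorial singularities along $\Delta/l$. The curvature is at least $\lambda'f^*\theta$, where $\theta$ is a K\"ahler form of degree one on $C$. Take the geometric mean of this metric and a smooth semipositive one, with weights $1-\eta$ and $\eta$. The resulting metric $h$ has multiplier ideal $\scO(-\Delta_\eta)$, and curvature at least $(1-\eta)\lambda'f^*\theta$.

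We use the positivity theorem for direct images \cite{PT}, in the form of \cite[Theorem 21.1]{HPS}. For a projective surjective morphism $f$ of complex manifolds and a line bundle $N$ with a semipositively curved singular metric $h$, it states that the $L^2$ metric on $f_*(K_{\W/C}\otimes N\otimes\mathcal J(h))$ is semipositively curved. Apply this over discs in $C$, after twisting $h$ by a local potential for $\theta$. It shows that every quotient bundle of
\[\E=f_*\scO(K_{\W/C}+k\scL-\Delta_\eta)\]
has slope at least $(1-\eta)\lambda'$. The image of the trace map $\E\to\E_k^+$ therefore lies in the Harder-Narasimhan subbundle with slopes at least $(1-\eta)\lambda'$.

The form $z\tilde s/dz$ of Lemma \ref{extension} is a local section of $\E$, so $s\in\G^{(1-\eta)\lambda'}M_k$. Letting $\eta\to0$ and $\lambda'\to\lambda$ gives $s\in\G^\lambda M_k$.
\end{proof}

\subsection{The filtration of two fillings}

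Now let $(\X',\scL')$ agree with $(\X,\scL)$ away from $0$, and mark its invariants with primes. The sheaves $\E_k$ and $\E_k'$ agree away from $0$, as do $\E_k^+$ and $\E_k'^+$. Define $\F^\lambda R_k$ and $\G^\lambda M_k$ to be the images, in the fibres over $0$, of
\[\E_k\cap z^{\lceil\lambda\rceil}\E'_k\qquad\text{and}\qquad\E_k^+\cap z^{\lceil\lambda\rceil}\E_k'^+.\]
Then $\F$ is multiplicative and Definition \ref{def-adjoint}(i) holds. The algebras $\bigoplus\E_k$ and $\bigoplus\E_k'$ are finitely generated, so \eqref{bounded} holds after twisting $\scL'$ by a multiple of the fibre. The jumping numbers are the exponents of the elementary divisors of one lattice relative to the other. Thus
\[w_\F(k)=\deg\E'_k-\deg\E_k,\qquad w_\G(k)=\deg\E_k'^+-\deg\E_k^+.\]

\begin{proposition}\label{fillings}
The filtration $\G$ is adjoint to $\F$. The hypotheses of Theorem \ref{thm-filt} hold with $\kappa+n!\hat Sb=\CM(\X',\scL')-\CM(\X,\scL)$.
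\end{proposition}

\begin{proof}
By Lemma \ref{duality} we may take $b=b_0'-b_0$ and $\kappa=-2\,n!\,(b'_1-b_1)$.

To verify (ii), take $\V=\E_{lk}\cap z^{\lceil l\lambda\rceil}\E'_{lk}$, and choose $\W$ to map to $\X'$ as well. On $\W$ we have $\scL'=\scL+\Gamma$ for a divisor $\Gamma$ supported on $\W_0$. By the definition of $\V$,
\[\Delta/l\geq\lambda\W_0-k\Gamma.\]
Let $\tilde s$ be given by Lemma \ref{extension}, and let $E$ be a component of $\W_0$ of multiplicity $\beta$. As a rational section of $K_\W+k\scL$, the form $\tilde s$ satisfies
\[\ord_E(\tilde s)+1\geq(1-\eta)\ord_E(\Delta)/l.\]
This includes the case $E=S$. Its order $\ord'_E$ as a rational section of $K_\W+k\scL'$ therefore satisfies
\[\ord'_E(\tilde s)+1\geq\lambda\beta-\eta\ord_E(\Delta)/l>(\lceil\lambda\rceil-1)\beta,\]
provided $\eta$ is small. Here we use that $\W$ and $\Delta$ were chosen before $\eta$.

It follows that $z^{1-\lceil\lambda\rceil}\tilde s$ is a holomorphic section of $K_\W+k\scL'$ over a neighbourhood of $0$. Hence $z\tilde s/dz$ lies in $z^{\lceil\lambda\rceil}\E_k'^+$, and $s\in\G^\lambda M_k$.
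\end{proof}

\subsection{Proofs of the main results}

\begin{proof}[Proof of Theorem \ref{intro-approx}]
Apply Theorem \ref{thm-filt} to the filtrations of Propositions \ref{HN} and \ref{fillings}, for which $\nu=\nu_\F$. Twisting by a line bundle from $C$ only translates $\nu$. Replacing $\scL$ by a power rescales both sides of each assertion equally.
\end{proof}

\begin{proof}[Proof of Theorem \ref{intro-pos} and of the inequality in Theorem \ref{intro-min}]
By K-semistability and Theorem \ref{intro-approx}, we have $0\leq de+c_nV$ for all $d\geq1$. Hence $e\geq0$.
\end{proof}

Corollary \ref{intro-nef} follows, since the CM line bundle is compatible with base change.

\begin{proof}[Proof of Corollary \ref{intro-calabi}]
By \cite[Theorem 1.4]{Der},
\[\DF(\mathcal T_d)\geq-c_n'V\|S(\omega)-\hat S\|_p\|\mathcal T_d\|_q.\]
Divide by $d$, let $d\to\infty$, and apply Theorem \ref{intro-approx}.
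\end{proof}

\begin{proof}[Proof of the equality statement in Theorem \ref{intro-min}]
If the isomorphism extends, the CM degrees clearly agree. Conversely, uniform K-stability and Theorem \ref{intro-approx} give $e\geq\delta\|\nu\|_1$. So if $e=0$, then $\nu$ is the Dirac mass at its mean
\[\bar\lambda=\frac{\scL'^{n+1}-\scL^{n+1}}{(n+1)V}.\]

Let $\W$ be a common resolution of $\X$ and $\X'$, and write $\scL'=\scL+\Gamma$ as above. Let $\lambda_+$ be the least number such that $\Delta=\lambda_+\W_0-\Gamma$ is effective, and let $E$ be a component of $\W_0$ not contained in $\Delta$. For large $k$, some local section of $\E'_k$ does not vanish along $E$. Multiply it by the least power $z^\mu$ which puts it in $\E_k$. Then $\mu\geq k\lambda_+$, and we obtain a non-zero element of $\F^{k\lambda_+}R_k$. As $R$ is a domain, multiplying powers of this element by arbitrary sections shows that $u_\F(\lambda)>0$ for all $\lambda<\lambda_+$. Hence $\bar\lambda\geq\lambda_+$, and
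\[\sum_{i=0}^n\Delta.\scL^i.\scL'^{n-i}=(n+1)V(\lambda_+-\bar\lambda)\leq0.\]

Every term on the left is non-negative, so $\Delta.\scL'^n=0$. This means that $\Delta$ is exceptional over $\X'$. It is also nef over $\X'$, being numerically equivalent to $\scL$ there. By the negativity lemma $\Delta=0$, so $\scL'=\scL+\lambda_+\W_0$. The number $\lambda_+$ is an integer, as $\W_0$ has a component of multiplicity one. Near $0$, both $\X$ and $\X'$ are normal, so both are the relative ample model of $(\W,\scL)$. Thus the isomorphism extends.
\end{proof}

\begin{proof}[Proof of Corollary \ref{intro-sep}]
The inequality of Theorem \ref{intro-min} applies in both directions, so the CM degrees are equal. The general fibre is normal because $\X_0$ is, and $\X'_0$ is reduced. Hence $\X'$ is normal along $\X_0'$, and the equality statement applies.
\end{proof}

\end{document}
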